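# Real rank zero does not imply comparison

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every separable unital C\*-algebra embeds into one of real rank zero in such a way that no new Cuntz subequivalences appear. Simplicity and uniqueness of the quasitrace can be preserved. We obtain three simple C\*-algebras of real rank zero: one containing a finite and an infinite projection, one that is stably finite of infinite stable rank, and one with stable rank one, a unique quasitrace and perforated $K_0$-group. Thus simple C\*-algebras of real rank zero need not be pure. Rørdam's dichotomy problem and the separativity problem for exchange rings both have negative answers. A short independent argument answers the Global Glimm Problem in the negative.

## 1. Introduction

A C\*-algebra is *pure* if it has strict comparison and is almost divisible. Antoine, Perera, Thiel and Vilalta [APTV] single out several open problems about this notion. The Toms–Winter conjecture and much of its non-simple version have since been settled [O, Th, EHSSTW]. This paper concerns the following problem from their introduction.

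> Are all non-elementary simple C\*-algebras of real rank zero pure? Is there a real rank zero version of Rørdam's simple C\*-algebra with a finite and an infinite projection?

See also [R1], [STW, Problems XXIX and LX], and the recent account in [ABCPV].

**Previous results.** Without real rank zero, simple C\*-algebras can have perforated $K_0$ or arbitrary stable rank (Villadsen [V1, V2]), and can contain both finite and infinite projections (Rørdam [R1]). These constructions did not yield examples of real rank zero; see in particular [R2].

With real rank zero, the known results go in the positive direction:

- Projections have Riesz decomposition [Z], and are weakly divisible in the simple non-elementary case [PR].
- A simple algebra of real rank zero with the corona factorization property is stably finite or purely infinite [OPR].
- A simple separative algebra of real rank zero has stable rank one or is purely infinite [AGOP].
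- A nowhere scattered algebra of real rank zero with controlled comparison is pure [APTV, Theorem A].

To my knowledge, it was not known whether any of the additional hypotheses in the last three statements could fail. We show that they all can.

**Results.** A *quasitrace* means a normalized 2-quasitrace. We call a unital C\*-algebra *monotracial* if it has exactly one quasitrace and this quasitrace is a trace.

**Theorem A.** *Every separable unital C\*-algebra $A$ embeds unitally into a separable C\*-algebra $B$ of real rank zero such that*

1. *$\mathrm{Cu}(A)\to\mathrm{Cu}(B)$ is an order embedding;*
2. *$\mathrm{sr}(B)\ge \mathrm{sr}(A)$;*
3. *every tracial state of $A$ extends to a tracial state of $B$;*
4. *$B$ is simple if $A$ is simple, and monotracial if $A$ is monotracial.*

**Theorem B.** *Every separable, unital, simple, stably finite C\*-algebra $A$ embeds unitally into a separable simple C\*-algebra $B$ of real rank zero and stable rank one such that $K_0(A)\to K_0(B)$ is an order embedding. If $A$ is monotracial, so is $B$. If $A$ has stable rank one, then $\mathrm{Cu}(A)\to\mathrm{Cu}(B)$ is an order embedding.*

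**Corollary C.** *There are separable, unital, simple C\*-algebras $B_1,B_2,B_3$ of real rank zero with the following properties.*

1. *$B_1$ is finite and $M_2(B_1)$ is infinite. In particular, $B_1$ is neither stably finite nor purely infinite, and it is a non-separative exchange ring.*
2. *$B_2$ is stably finite and has infinite stable rank.*
3. *$B_3$ is monotracial and has stable rank one, but $K_0(B_3)$ is not weakly unperforated. Strict comparison fails already for projections, so $B_3$ is not pure.*

Part 1 answers the separativity problem for exchange rings posed in [AGOP]. Part 3 shows that controlled comparison cannot be dropped from [APTV, Theorem A], even when all the alternative hypotheses of that theorem hold at once.

We do not claim that these algebras are nuclear or exact. The nuclear versions of the questions, and the separativity problem for von Neumann regular rings, are not settled here.

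Another problem highlighted in [APTV] is the Global Glimm Problem [STW, Problem LXXIII]. It asks whether every nowhere scattered C\*-algebra (no quotient has a nonzero elementary ideal) has the Global Glimm Property. The answer is known to be positive for real rank zero, for stable rank one, and for finite-dimensional Hausdorff primitive spectrum; see [TV, BK].

**Theorem D.** *There is a separable, unital, nowhere scattered AH algebra with no two orthogonal full positive elements. It therefore fails the Global Glimm Property.*

**Method.** We freely adjoin a sign to one self-adjoint element at a time. The main point is that this creates no new subequivalences. We rewrite a subequivalence in the larger algebra as the absence of nonzero solutions to finitely many linear and quadratic equations. The Hahn–Banach theorem turns this into a single operator inequality. A triangular factorization then lets us replace the new projection by a matrix over the original algebra. Simplicity comes from a Baire category argument.

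The overall plan is modelled on Bergman's universal ring constructions [B] and Wehrung's embeddings into refinement monoids [W]. Lemma 2.3 is a form of the S-procedure of control theory [MT], and Lemma 2.4 is the usual linearization trick. Convexity of state spaces was recently used in a different way, to disprove $K_1$-injectivity of properly infinite algebras, in [RRT].

## 2. Left invertible matrices

C\*-algebras other than stabilizations are unital, and so are homomorphisms and representations. We often suppress representations from the notation. An element of $A$ acts diagonally on $H^M$, and so commutes with scalar matrices. We write $\precsim$ for Cuntz subequivalence.

A rectangular matrix $F$ over $A$ is left invertible if and only if $F^*F$ is invertible. This is an open condition, and it does not depend on the ambient C\*-algebra.

**Lemma 2.1.** *Let $a,b\in M_n(A)_+$ and $\varepsilon>0$. For $z\in M_n(A)$ put*
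$$C(z)=\begin{pmatrix}(\varepsilon-a)_+\\ bz\end{pmatrix}.$$
*If $a\precsim b$, then some $C(z)$ is left invertible. If some $C(z)$ is left invertible, then $(a-\varepsilon)_+\precsim b$.*

*Proof.* We have $C(z)^*C(z)=(\varepsilon-a)_+^2+z^*b^2z$. The element $(\varepsilon-a)_+^2+a$ is invertible. If $a\precsim b$, we can make $z^*b^2z$ arbitrarily close to $a$, which proves the first claim.

If $C(z)^*C(z)\ge\kappa>0$, multiply on both sides by $a'=(a-\varepsilon)_+$. This gives $\kappa a'^2\le a'z^*b^2za'\precsim b$. ∎

**Definition.** An inclusion $A\subseteq B$ is *conservative* if the following holds for all rectangular matrices $c,d,e$ over $A$ of compatible sizes: if $c+dze$ is left invertible for some matrix $z$ over $B$, then it is left invertible for some matrix $z$ over $A$.

Compositions of conservative inclusions are conservative. If each inclusion in $A_0\subseteq A_1\subseteq\cdots$ is conservative, then so is $A_0\subseteq\overline{\bigcup_k A_k}$, by openness.

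**Lemma 2.2.** *If $A\subseteq B$ is conservative, then $\mathrm{Cu}(A)\to\mathrm{Cu}(B)$ is an order embedding and $\mathrm{sr}(A)\le\mathrm{sr}(B)$.*

*Proof.* Suppose that $a,b\in M_n(A)_+$ and $a\precsim b$ over $B$. Lemma 2.1 gives $(a-\varepsilon)_+\precsim b$ over $A$ for every $\varepsilon>0$. Hence $a\precsim b$ over $A$.

Now let $a,b\in(A\otimes\mathcal K)_+$ with $a\precsim b$ over $B$. Given $\varepsilon>0$, choose $\varepsilon'>0$ with $(a-\varepsilon)_+\precsim(b-\varepsilon')_+$ over $B$. Both cut-downs are Cuntz equivalent in $A\otimes\mathcal K$ to matrices over $A$, so the first case applies.

By [HV], $\mathrm{sr}(A)\le n$ if and only if, for every left invertible column $\binom ce$ with $c\in A^n$ and $e\in A$, some $c+ze$ with $z\in A^n$ is left invertible. This condition passes from $B$ to $A$. ∎

**Lemma 2.3 (separation).** *Let $L$ be a matrix over $A$ with $N$ columns, and let $\mathcal Q$ be a real vector space of Hermitian matrices in $M_N(\mathbb C)$. Suppose that in every representation of $A$, on any Hilbert space $H$, the only $v\in H^N$ satisfying*
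$$Lv=0,\qquad \langle Qv,v\rangle=0\quad(Q\in\mathcal Q)$$
*is $v=0$. Then there are $R>0$ and $Q\in\mathcal Q$ with $RL^*L+Q\ge1$.*

*Proof.* Let $Q_1,\dots,Q_m$ span $\mathcal Q$. The set
$$\{(\varphi(L^*L),\varphi(Q_1),\dots,\varphi(Q_m)):\varphi\text{ a state of }M_N(A)\}$$
is compact and convex. It does not contain $0$, since every state of $M_N(A)$ is a vector state on $H^N$ for some representation of $A$.

Separating this set from $0$ gives real numbers $y_j$ with $y_0L^*L+\sum_{j\ge1} y_jQ_j\ge1$. We may increase $y_0$ to make it positive. ∎

**Lemma 2.4 (linearization).** *Let $A\subseteq B$ and $\mathcal G\subseteq B$. Every matrix $z$ over the (non-closed) algebra generated by $A$ and $\mathcal G$ can be written as*
$$z=\alpha+\beta V(1-\gamma V)^{-1}\delta .$$
*Here $\alpha,\beta,\gamma,\delta$ are matrices over $A$, the $M\times M$ matrix $\gamma$ is strictly lower triangular, and $V$ is diagonal with entries in $\mathcal G$.*

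*Proof.* The inverse exists because $\gamma V$ is nilpotent. Suppose first that $z$ has the single nonzero entry $a_Mg_Ma_{M-1}\cdots a_1g_1a_0$ in position $(i,j)$. Take $V=\mathrm{diag}(g_1,\dots,g_M)$, $\gamma_{l+1,l}=a_l$, $\beta_{i,M}=a_M$ and $\delta_{1,j}=a_0$, with all other entries zero.

For sums, take block diagonal sums of the $V$'s and of the $\gamma$'s, and concatenate the $\beta$'s and the $\delta$'s. Terms over $A$ go into $\alpha$. ∎

## 3. Adjoining a sign

For $h=h^*\in A$, let $A[h]$ be the universal C\*-algebra generated by $A$ and a self-adjoint unitary $u$ with $h=u|h|$. In terms of the projection $P=(1+u)/2$, the relation reads
$$Ph_+=h_+,\qquad Ph_-=0 .$$
Every representation of $A$ extends to $A[h]$ by taking $P=1_{[0,\infty)}(h)$. Hence $A\subseteq A[h]$.

For $\theta>0$, the self-adjoint element $h+\theta u=u(|h|+\theta)$ is invertible. So $h$ is a limit of invertible self-adjoint elements of $A[h]$.

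**Lemma 3.1.** *For a dense set of $Y\in M_M(\mathbb C)$, there is a continuous path $(T_\lambda)_{\lambda\in[0,1]}$ of lower triangular complex matrices such that*
$$T_0=0,\qquad T_1=1,\qquad \operatorname{Re}\big(T_\lambda^*Y(1-T_\lambda)\big)\le0 .$$

*Proof.* By Gaussian elimination, a dense set of matrices $Y$ factor as $Y=Y_1Y_2$, where $Y_1$ is upper triangular, $Y_2$ is lower triangular, and both are invertible. The matrix $Y_2^{-1}Y_1^*$ is then lower triangular and invertible.

Choose $\omega\in\mathbb T$ with $\operatorname{Re}\omega<0$ such that $W=\omega Y_2^{-1}Y_1^*$ has no eigenvalue in $(-\infty,0]$. The last requirement excludes only finitely many $\omega$. Put
$$G_\lambda=(\lambda+(1-\lambda)W)^{-1},\qquad T_\lambda=\lambda G_\lambda .$$
These matrices are lower triangular, with $T_0=0$ and $T_1=1$. Since $1-T_\lambda=(1-\lambda)WG_\lambda$, we get
$$T_\lambda^*Y(1-T_\lambda)=\omega\,\lambda(1-\lambda)\,G_\lambda^*Y_1Y_1^*G_\lambda .$$
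The real part of this matrix is at most $0$. ∎

**Theorem 3.2.** *The inclusion $A\subseteq A[h]$ is conservative.*

*Proof.* Let $c+dze$ be left invertible, where $c,d,e$ are over $A$ and $z$ is over $A[h]$. By density and Lemma 2.4, we may assume that
$$z=\alpha_0+\beta_0P_M(1-\gamma P_M)^{-1}\delta_0,\qquad P_M=\mathrm{diag}(P,\dots,P),$$
with $\gamma$ strictly lower triangular. Put $\alpha=c+d\alpha_0e$, $\beta=d\beta_0$ and $\delta=\delta_0e$. For any lower triangular $M\times M$ matrix $T$, the matrix $\gamma T$ is nilpotent, so we can define
$$F(T)=\alpha+\beta T(1-\gamma T)^{-1}\delta=c+d\big(\alpha_0+\beta_0T(1-\gamma T)^{-1}\delta_0\big)e .$$
We know that $F(P_M)$ is left invertible. It suffices to find a lower triangular $T\in M_M(A)$ for which $F(T)$ is left invertible.

*Step 1: a system with no nonzero solution.* Let $n$ be the number of columns of $c$. In a representation of $A$ on $H$, define for $v=(\xi,s,t)\in H^n\oplus H^M\oplus H^M$
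$$Lv=\big(\alpha\xi+\beta s,\ \ s+t-\gamma s-\delta\xi,\ \ h_-s,\ \ h_+t\big).$$
Thus $L$ is a matrix over $A$. Suppose that $Lv=0$ and that $\langle t_j,s_i\rangle=0$ for all $i,j$. We claim that $v=0$.

Since $h_-s_i=0$ and $h_+t_j=0$, the subspaces
$$h_+H+\operatorname{span}\{s_i\}\qquad\text{and}\qquad h_-H+\operatorname{span}\{t_j\}$$
are orthogonal. The projection onto the closure of the first therefore satisfies the defining relations of $P$. It extends our representation to $A[h]$.

In this extension $\eta=s+t$ satisfies $P_M\eta=s$. Hence $\eta=(1-\gamma P_M)^{-1}\delta\xi$, and
$$F(P_M)\xi=\alpha\xi+\beta s=0 .$$
Left invertibility gives $\xi=0$. Then $\eta=0$, and so $s=t=0$.

*Step 2: an inequality.* Apply Lemma 2.3 to the Hermitian forms $v\mapsto\operatorname{Re}\langle Yt,s\rangle$, for $Y\in M_M(\mathbb C)$. After a small perturbation of the resulting matrix, we obtain $R>0$ and a matrix $Y$ as in Lemma 3.1 such that
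$$R\|Lv\|^2+\operatorname{Re}\langle Yt,s\rangle\ \ge\ \tfrac12\|v\|^2 \tag{1}$$
in every representation of $A$ and for every $v$.

*Step 3: replacing the projection.* Take the path $T_\lambda$ from Lemma 3.1, and let $K$ bound all $\|T_\lambda\|$ and $\|1-T_\lambda\|$. Choose $\varepsilon>0$ with $4RK^2\varepsilon^2\le\frac14$. Let $f\colon\mathbb R\to[0,1]$ be continuous, equal to $0$ on $(-\infty,-\varepsilon]$ and equal to $1$ on $[\varepsilon,\infty)$.

Applying the matrix-valued function $r\mapsto T_{f(r)}$ to $h$ gives a lower triangular $T\in M_M(A)$ with
$$\|h_-T\|\le K\varepsilon,\qquad\|h_+(1-T)\|\le K\varepsilon,\qquad \operatorname{Re}\big(T^*Y(1-T)\big)\le0 .$$

Represent $A$ faithfully on $H$. Given $\xi\in H^n$, put
$$\eta=(1-\gamma T)^{-1}\delta\xi,\qquad s=T\eta,\qquad t=(1-T)\eta,\qquad v=(\xi,s,t).$$
The first component of $Lv$ is $F(T)\xi$ and the second is $0$. Also $\|\eta\|^2=\|s+t\|^2\le2\|v\|^2$. Therefore
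$$\|Lv\|^2\le\|F(T)\xi\|^2+4K^2\varepsilon^2\|v\|^2,\qquad \operatorname{Re}\langle Yt,s\rangle\le0 .$$
Now (1) gives
$$R\|F(T)\xi\|^2\ge\tfrac14\|v\|^2\ge\tfrac14\|\xi\|^2 .$$
Hence $F(T)$ is left invertible. ∎

## 4. Adjoining a unitary polar part

For $x\in A$, let $A\{x\}$ be the universal C\*-algebra generated by $A$ and a unitary $u$ with $x=u|x|$. In this algebra, $x$ is a limit of the invertible elements $u(|x|+\theta)$, $\theta>0$.

**Lemma 4.1.** *Let $A$ be finite and represented on $H$. Suppose that $s,t\in H^M$ satisfy*
$$x^*t_i=|x|s_i,\qquad\langle s_i,s_j\rangle=\langle t_i,t_j\rangle\qquad\text{for all }i,j.$$
*Then the direct sum of the given representation with a suitable other one extends to a representation of $A\{x\}$ in which $us_i=t_i$ for all $i$. In particular, $A\subseteq A\{x\}$.*

*Proof.* If $x$ is invertible, then $u=x|x|^{-1}$ works.

Otherwise $x$ is neither left nor right invertible, since $A$ is finite. So there is a representation on some $H'$ in which both $x$ and $x^*$ have nonzero kernel. Let $\tilde H$ be the sum of $H$ and $\kappa$ copies of $H'$, where $\kappa\ge\dim H+\dim H'$ is an infinite cardinal. By the hypotheses, the map
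$$|x|\zeta+\sum_i\lambda_is_i\longmapsto x\zeta+\sum_i\lambda_it_i\qquad(\zeta\in\tilde H,\ \lambda_i\in\mathbb C)$$
is well defined and isometric. The orthogonal complements of its domain and range both have dimension $\kappa$. So it extends to a unitary on $\tilde H$. ∎

Say that $A\subseteq B$ *stably reflects comparison* if, whenever $a,b\in M_n(A)_+$ satisfy $a\precsim b$ over $B$ and $\varepsilon>0$, there is $M$ such that
$$(a-\varepsilon)_+\oplus1_M\precsim b\oplus1_M\quad\text{over }A .$$
Conservative inclusions have this property. It passes to compositions, by using $\varepsilon/2$ twice. It also passes to closures of increasing unions, because $a\precsim b$ in the limit implies $(a-\varepsilon/2)_+\precsim b$ at some finite stage.

**Theorem 4.2.** *If $A$ is finite, then $A\subseteq A\{x\}$ stably reflects comparison.*

*Proof.* Let $a,b\in M_n(A)_+$ with $a\precsim b$ over $A\{x\}$, and let $0<\varepsilon<1$. By Lemmas 2.1 and 2.4, the column $C(z)$ is left invertible for some
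$$z=\alpha+\beta V(1-\gamma V)^{-1}\delta,\qquad V=\mathrm{diag}(V_1,\dots,V_M),\quad V_i\in\{u,u^*\}.$$

Let $v=(\xi,s,t)\in H^n\oplus H^M\oplus H^M$. Put $(s_i',t_i')=(s_i,t_i)$ if $V_i=u$, and $(s_i',t_i')=(t_i,s_i)$ if $V_i=u^*$. Define matrices $\Gamma,\Lambda,L$ over $A$ by
$$\Gamma v=\alpha\xi+\beta t',\qquad \Lambda v=s'-\gamma t'-\delta\xi,$$
$$Lv=\big((\varepsilon-a)_+\xi,\ \ b\Gamma v,\ \ \Lambda v,\ \ x^*t-|x|s\big).$$

Suppose that $Lv=0$ and $\langle s_i,s_j\rangle=\langle t_i,t_j\rangle$ for all $i,j$. In the representation given by Lemma 4.1 we have $t'=Vs'$. Hence $s'=(1-\gamma V)^{-1}\delta\xi$ and $\Gamma v=z\xi$. Thus $C(z)\xi=0$, which gives $\xi=0$ and then $v=0$.

By Lemma 2.3 there are $R>0$ and a Hermitian $Y\in M_M(\mathbb C)$ such that, in every representation and for every $v$,
$$R\|Lv\|^2+\langle Ys,s\rangle-\langle Yt,t\rangle\ge\|v\|^2. \tag{2}$$

Choose $\theta>0$ with $R\theta^2\le\frac12$, and let $w=x(|x|+\theta)^{-1}$. Then
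$$\|w\|\le1,\qquad\|x^*-|x|w^*\|\le\theta,\qquad\|x^*w-|x|\,\|\le\theta .$$
Let $E=1_{[0,\infty)}(Y)$. For $\eta\in H^M$ put
$$s=w^*E\eta+(1-E)\eta,\qquad t=E\eta+w(1-E)\eta .$$
Then $\|s\|^2+\|t\|^2\ge\|\eta\|^2$ and $\|x^*t-|x|s\|\le\theta\|\eta\|$. Moreover,
$$\langle Ys,s\rangle-\langle Yt,t\rangle=\big\langle\big(Y_+\otimes(ww^*-1)+Y_-\otimes(w^*w-1)\big)\eta,\eta\big\rangle\le0 .$$

The map $J(\xi,\eta)=(\xi,s,t)$ is given by a matrix over $A$. From (2) we obtain
$$\|(\varepsilon-a)_+\xi\|^2+\|b\Gamma J(\xi,\eta)\|^2+\|\Lambda J(\xi,\eta)\|^2\ge\frac{\|\xi\|^2+\|\eta\|^2}{2R}.$$
This says that the column of Lemma 2.1 for the pair $a\oplus1_M$, $b\oplus1_M$ is left invertible at $\binom{\Gamma J}{\Lambda J}\in M_{n+M}(A)$. Hence $(a-\varepsilon)_+\oplus1_M\precsim b\oplus1_M$ over $A$. ∎

## 5. Generic extensions

We treat the two constructions together. In this section one of the following holds:

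- $\mathcal E=A_{sa}$ and $A_x=A[x]$;
- $A$ is finite, $\mathcal E=A$, and $A_x=A\{x\}$.

**Theorem 5.1.** *Let $A$ be separable, simple and infinite-dimensional. Then $A_x$ is simple for a comeagre set of $x\in\mathcal E$.*

*Proof.* Let $D$ be the universal C\*-algebra generated by $A$ and a unitary $u$, taken self-adjoint in the first case. Then $D$ is separable. Let $\mathcal R(x)$ be the class of representations of $D$ on nonzero Hilbert spaces that annihilate $x-u|x|$.

For $w$ in a countable dense subset of $D$ and rationals $r<r'$, put
$$Z(w,r,r')=\{x\in\mathcal E:\ \|\sigma(w)\|\ge r'\text{ and }\|\sigma'(w)\|\le r\text{ for some }\sigma,\sigma'\in\mathcal R(x)\}.$$
These sets are closed, as one sees by taking ultraproducts of representations. If $A_x$ is not simple, then $x$ lies in one of them. So it suffices to show that each $Z=Z(w,r,r')$ has empty interior.

Suppose that $Z$ contains the closed ball of radius $\theta>0$ about $x$. Choose $\sigma\in\mathcal R(x)$ with $\|\sigma(w)\|>r$. Passing to a cyclic subrepresentation, we may assume that $\sigma$ acts on a separable Hilbert space $H$. Put $U=\sigma(u)$.

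Every representation of $A$ is faithful, and its image contains no nonzero compact operator. By Voiculescu's theorem [Vo], any two representations of $A$ on separable spaces are therefore approximately unitarily equivalent. So there are irreducible representations $\rho_k$ of $A$ on $H$ with $\rho_k(a)\to\sigma(a)$ in norm for all $a\in A$.

By Kaplansky's density theorem, there are contractions $a_k\in\mathcal E$ with $\rho_k(a_k)\to U$ in the strong-\* topology. Put $x_k=x+\theta a_k\in Z$ and $S=\sigma(|x|)+\theta$. Then $\rho_k(x_k)\to US$ in the strong-\* topology. In particular,
$$\rho_k(x_k)\to US\quad\text{and}\quad\rho_k(|x_k|)\to S\qquad\text{strongly.} \tag{3}$$

Since $x_k\in Z$, there is a nonzero quotient of $A_{x_k}$ in which $w$ has norm at most $r$. This quotient contains $A$, because $A$ is simple. A representation of a C\*-subalgebra extends to a representation of the whole algebra on a larger space. We thus obtain $\sigma_k\in\mathcal R(x_k)$ on some $H_k\supseteq H$ with
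$$\|\sigma_k(w)\|\le r,\qquad\sigma_k(a)\zeta=\rho_k(a)\zeta\quad(a\in A,\ \zeta\in H).$$

Let $D_0$ be the set of $y\in D$ such that $\|\sigma_k(y)\zeta-\sigma(y)\zeta\|\to0$ for all $\zeta\in H$. It is a closed subalgebra containing $A$.

We have $\sigma_k(u)\rho_k(|x_k|)\zeta=\rho_k(x_k)\zeta$. By (3), it follows that $\|\sigma_k(u)S\zeta-US\zeta\|\to0$. Since $S$ is invertible on $H$, this shows that $u\in D_0$. Also
$$\|\sigma_k(u^*)\zeta-U^*\zeta\|=\|\zeta-\sigma_k(u)U^*\zeta\|\to0,$$
so $u^*\in D_0$. Hence $D_0=D$. It follows that $\|\sigma(w)\|\le r$, a contradiction. ∎

**Proposition 5.2.** *Let $\tau$ be a tracial state on $A$. Then $\tau$ extends to a tracial state on every $A_x$. For a comeagre set of $x\in\mathcal E$, only one quasitrace on $A_x$ extends $\tau$.*

*Proof.* In the finite von Neumann algebra $N=\pi_\tau(A)''$ we can write $\pi_\tau(x)=U|\pi_\tau(x)|$ with $U$ unitary, and with $U$ self-adjoint if $x$ is. This gives the extension.

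Let $\nu(x)$ be the trace of the kernel projection of $\pi_\tau(x)$. Then
$$\nu(x)=\inf_{\varepsilon>0}\tau\big((1-|x|/\varepsilon)_+\big).$$
So $\nu$ is upper semicontinuous, and $\{\nu=0\}$ is a $G_\delta$ set.

This set is also dense. Let $p_\lambda\in N$ be the kernel projection of $\pi_\tau(x)-\lambda$, for $\lambda\in\mathbb R$. If $\Phi\subseteq\mathbb R$ is finite and $\lambda\notin\Phi$, then $\prod_{\mu\in\Phi}(\pi_\tau(x)-\mu)$ annihilates $\bigvee_{\mu\in\Phi}p_\mu$ and acts as a nonzero scalar on $p_\lambda$. Thus $p_\lambda\wedge\bigvee_{\mu\in\Phi}p_\mu=0$. It follows that $\sum_\lambda\tau(p_\lambda)\le1$, so $\nu(x-\lambda)=0$ for all but countably many $\lambda$.

Now suppose that $\nu(x)=0$, and let $\tau'$ be a quasitrace on $A_x$ extending $\tau$. Put $\operatorname{rk}(y)=\lim_m\tau'(|y|^{1/m})$. By [BH], $\tau'$ is norm continuous and $\operatorname{rk}$ is a dimension function. In particular, $\operatorname{rk}$ is subadditive, invariant under adjoints, monotone for $\precsim$, and not increased by multiplication on either side.

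The contraction $v_\varepsilon=x\max(|x|,\varepsilon)^{-1}\in A$ satisfies $u-v_\varepsilon=u(1-|x|/\varepsilon)_+$. Hence $\operatorname{rk}(u-v_\varepsilon)\to\nu(x)=0$ as $\varepsilon\to0$.

Let $y=w^*w$, where $w$ is a polynomial in $u,u^*$ with coefficients in $A$. Let $y_\varepsilon\in A_+$ be obtained by substituting $v_\varepsilon$ for $u$. Telescoping shows that $\operatorname{rk}(y-y_\varepsilon)\to0$.

For $\lambda\ge0$ we have $y-\lambda\le(y_\varepsilon-\lambda)_++|y-y_\varepsilon|$. Multiplying on both sides by $(y-\lambda)_+$ shows that $(y-\lambda)_+$ is Cuntz below the right-hand side. By symmetry,
$$\big|\operatorname{rk}((y-\lambda)_+)-\operatorname{rk}((y_\varepsilon-\lambda)_+)\big|\le\operatorname{rk}(y-y_\varepsilon).$$
Now $\tau'(y)=\int_0^\infty\operatorname{rk}((y-\lambda)_+)\,d\lambda$, likewise for $y_\varepsilon$, and the $y_\varepsilon$ are uniformly bounded. Therefore $\tau'(y)=\lim_{\varepsilon\to0}\tau(y_\varepsilon)$. Such elements $y$ are dense in $(A_x)_+$, so $\tau$ determines $\tau'$. ∎

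## 6. The main theorems

### Proof of Theorem A

If $A$ is finite-dimensional, take $B=A$. Otherwise we build
$$A=A_0\subseteq A_1\subseteq\cdots,\qquad A_{k+1}=A_k[h_k],\qquad B=\overline{\bigcup_kA_k}.$$
Once $A_j$ has been constructed, fix a dense sequence in $(A_j)_{sa}$. By the usual bookkeeping, each term of each of these sequences is assigned to infinitely many stages $k\ge j$, one term per stage. At stage $k$, choose $h_k\in(A_k)_{sa}$ within $2^{-k}$ of the assigned term.

If $A$ is simple, we take $h_k$ in the comeagre set of Theorem 5.1. If $A$ is monotracial, we take it in the comeagre set of Proposition 5.2. If both hold, we use the intersection. These properties then hold for every $A_k$, and hence for $B$. Tracial states extend at each step by Proposition 5.2.

The $h_k$ are dense in $B_{sa}$, and each is a limit of invertible self-adjoint elements. So $B$ has real rank zero. By Theorem 3.2 the inclusion $A\subseteq B$ is conservative, and Lemma 2.2 gives assertions 1 and 2. ∎

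### Proof of Theorem B

Again we may assume that $A$ is infinite-dimensional. Proceed as above, but alternate steps $A_k[h_k]$ with steps $A_k\{x_k\}$. Choose the $h_k$ and $x_k$ generically, so that they are dense in $B_{sa}$ and in $B$ respectively.

To continue the construction we need each $A_k$ to be simple and stably finite. Suppose that $A_k$ is. Then $A_{k+1}$ is simple by Theorem 5.1, and $A_k\subseteq A_{k+1}$ stably reflects comparison by Theorem 3.2 or 4.2. Infinite projections in simple C\*-algebras are properly infinite [C]. So if $A_{k+1}$ were not stably finite, we would have $1_{2n}\precsim1_n$ over $A_{k+1}$ for some $n$. This would give $1_{2n+M}\precsim1_{n+M}$ over $A_k$ for some $M$, which is impossible.

The limit $B$ is simple, has real rank zero, and has dense invertibles. It is monotracial if $A$ is. The inclusion $A\subseteq B$ stably reflects comparison.

Let $p,q$ be projections over $A$ with $[p]\le[q]$ in $K_0(B)$. Then $p\oplus1_m\precsim q\oplus1_m$ over $B$ for some $m$. Hence $p\oplus1_{m+M}\precsim q\oplus1_{m+M}$ over $A$ for some $M$, and $[p]\le[q]$ in $K_0(A)$. Thus $K_0(A)\to K_0(B)$ is an order embedding.

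If $\mathrm{sr}(A)=1$, projections can be cancelled from Cuntz inequalities over $A$ [RW, Section 4]. So $a\precsim b$ over $B$ implies $(a-\varepsilon)_+\precsim b$ over $A$ for all $\varepsilon>0$. We conclude as in Lemma 2.2. ∎

### Proof of Corollary C

**1.** Rørdam [R1] constructed a separable, unital, simple C\*-algebra that is finite but not stably finite. Passing to the largest matrix algebra over it that is still finite, we get a finite simple $A$ with $M_2(A)$ infinite. Let $B_1$ be given by Theorem A.

Then $M_2(B_1)$ is infinite. If $B_1$ were infinite, simplicity would give $1\oplus1\precsim1$ over $B_1$, hence over $A$. So $B_1$ is finite.

Unital C\*-algebras of real rank zero are exchange rings [AGOP, Theorem 7.2]. Separativity means that $2a=a+b=2b$ implies $a=b$ in the monoid $V(B_1)$ of Murray–von Neumann classes. Put $a=[1]$. Since $M_2(B_1)$ is infinite, $2a+e=2a$ for some $e\ne0$. Then $b=a+e$ satisfies $2a=a+b=2b$. But $a\neq b$, because $B_1$ is finite.

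**2.** Villadsen [V2] constructed a separable, unital, simple AH algebra of infinite stable rank. Apply Theorem A to it. The resulting algebra $B_2$ has infinite stable rank. It is simple and has a tracial state, so it is stably finite.

**3.** We first construct a simple monotracial algebra with perforated $K_0$, by Villadsen's method [V1, V2].

Let $X_1=\mathbb{CP}^2$ and $X_{k+1}=X_k\times\mathbb{CP}^{2^{k-1}}$. Let $\ell_j$ be the hyperplane line bundle pulled back from the $j$-th factor, and put $t_j=c_1(\ell_j)$. Choose points $z_k\in X_k$ such that, for each $j$, the images of the $z_k$ with $k\ge j$ are dense in $X_j$. Let $E_1$ be the trivial line bundle and put
$$E_{k+1}=\mathrm{pr}^*E_k\oplus\big((E_k)_{z_k}\otimes\ell_{k+1}\big).$$
Let $A$ be the limit of the section algebras $\Gamma(\operatorname{End}E_k)$ under the unital embeddings
$$f\longmapsto\mathrm{pr}^*f\oplus(f(z_k)\otimes1).$$

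Every nonzero section becomes nowhere vanishing at a later stage, so $A$ is simple. On tracial states, viewed as probability measures, the connecting map is $\mu\mapsto\frac12(\mathrm{pr}_*\mu+\delta_{z_k})$. It contracts norm distances by a factor $\frac12$, so $A$ has a unique tracial state $\tau$. Since $A$ is nuclear, it is monotracial by [H].

On $K_0$, the connecting map is $g\mapsto\mathrm{pr}^*g+\operatorname{rank}(g)[\ell_{k+1}]$. The class $g_1=2[\ell_1]-1\in K^0(X_1)$ is therefore sent to
$$g_k=2[\ell_1]-1+\sum_{j=2}^k2^{j-2}[\ell_j],\qquad\operatorname{rank}(g_k)=2^{k-1}.$$
Its total Chern class is $(1+t_1)^2\prod_{j=2}^k(1+t_j)^{2^{j-2}}$. Hence
$$c_{2^{k-1}+1}(g_k)=t_1^2\prod_{j=2}^kt_j^{2^{j-2}}\ne0 .$$
So no $g_k$ is the class of a vector bundle, and the limit class $g\in K_0(A)$ is not positive.

On the other hand, $2g_1$ has rank $2$ over a complex of real dimension $4$, so it is the class of a vector bundle. Thus $2g>0$. Note also that $g=[q]-[1]$, where $q$ is the projection corresponding to $\ell_1\oplus\ell_1$, and that $\tau(q)=2$.

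Let $B_3$ be given by Theorem B. The image of $g$ in $K_0(B_3)$ is not positive, while its double is positive and nonzero. In particular $1\not\precsim q$ over $B_3$, although the unique quasitrace takes the values $1$ and $2$ on these projections. ∎

## 7. The Global Glimm Problem

This section is independent of the previous ones. The characteristic class below is the top Dickson invariant, familiar from Borsuk–Ulam theorems for products of spheres [FH].

### Proof of Theorem D

*Construction.* Put $n_j=2^{j-1}$ and $\Sigma_k=\prod_{j=1}^{2k}S^{n_j}$. The group $G_k=(\mathbb Z/2)^{2k}$ acts freely on $\Sigma_k$ by the coordinatewise antipodal maps. The quotient is $\Omega_k=\prod_{j=1}^{2k}\mathbb{RP}^{n_j}$.

The group also acts on $M_2^{\otimes k}$. Its generators numbered $2i-1$ and $2i$ act on the $i$-th tensor factor by conjugation with
$$\begin{pmatrix}0&1\\1&0\end{pmatrix}\quad\text{and}\quad\begin{pmatrix}1&0\\0&-1\end{pmatrix}.$$
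Let $D_k$ be the algebra of continuous equivariant maps $\Sigma_k\to M_2^{\otimes k}$. It is the section algebra of a locally trivial $M_{2^k}$-bundle over $\Omega_k$. Let $D$ be the inductive limit under $f\mapsto(f\circ\mathrm{pr})\otimes1$. Thus $D$ is AH, in the sense of being an inductive limit of homogeneous C\*-algebras.

*$D$ is nowhere scattered.* The centre $C(\Omega_k)$ of $D_k$ is central in $D$. So an irreducible representation of $D$ maps each $D_k$ onto a copy of $M_{2^k}$, and its image is the UHF algebra $M_{2^\infty}$. No such image contains the compact operators. Hence no quotient of $D$ has a nonzero elementary ideal.

*Every self-adjoint $h\in D_k$ is scalar at some point.* The self-adjoint trace-zero matrices in $M_2^{\otimes k}$ have a real basis consisting of the $4^k-1$ nontrivial tensor products of Pauli matrices. The group $G_k$ acts on these basis elements by its nontrivial characters, each occurring once. So the trace-zero part of $h$ is a section of a real vector bundle over $\Omega_k$ with top Stiefel–Whitney class
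$$\prod_{0\ne v\in\mathbb F_2^{2k}}(v_1t_1+\dots+v_{2k}t_{2k})\ \in\ H^*(\Omega_k;\mathbb F_2)=\mathbb F_2[t_1,\dots,t_{2k}]/(t_j^{\,n_j+1}).$$

Order monomials lexicographically with $t_{2k}>\dots>t_1$. Exactly $2^{j-1}=n_j$ factors have leading term $t_j$. The leading monomial of the product is therefore $\prod_jt_j^{n_j}$, which is nonzero in the quotient. So the class is nonzero, and the section vanishes somewhere.

*Conclusion.* Suppose that $a,b\in D_+$ are orthogonal and full. Since $D$ is unital, there is $\varepsilon>0$ such that $(a-\varepsilon)_+$ and $(b-\varepsilon)_+$ are full. In every nonzero quotient of $D$, the spectrum of $a-b$ then contains a point above $\varepsilon$ and a point below $-\varepsilon$.

Choose $k$ and a self-adjoint $h\in D_k$ with $\|h-(a-b)\|<\varepsilon$. Take a point of $\Sigma_k$ at which $h$ is scalar, and extend it to a point of $\prod_{j\ge1}S^{n_j}$. Evaluation there is a unital homomorphism $D\to M_{2^\infty}$ that sends $a-b$ to within $\varepsilon$ of a scalar. This is a contradiction.

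Finally, a unital C\*-algebra with the Global Glimm Property contains a full element $x$ with $x^2=0$ [TV]. Then $x^*x$ and $xx^*$ are orthogonal and full. So $D$ does not have this property. ∎

## References

[ABCPV] P. Ara, J. Bosa, L. Cantier, E. Pardo, E. Vilalta, *Super adaptable graphs and the realization problem*, arXiv:2609.21420.

[AGOP] P. Ara, K. R. Goodearl, K. C. O'Meara, E. Pardo, *Separative cancellation for projective modules over exchange rings*, Israel J. Math. 105 (1998).

[APTV] R. Antoine, F. Perera, H. Thiel, E. Vilalta, *Pure C\*-algebras*, arXiv:2406.11052.

[B] G. M. Bergman, *Coproducts and some universal ring constructions*, Trans. Amer. Math. Soc. 200 (1974).

[BH] B. Blackadar, D. Handelman, *Dimension functions and traces on C\*-algebras*, J. Funct. Anal. 45 (1982).

[BK] E. Blanchard, E. Kirchberg, *Global Glimm halving for C\*-bundles*, J. Operator Theory 52 (2004).

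[C] J. Cuntz, *The structure of multiplication and addition in simple C\*-algebras*, Math. Scand. 40 (1977).

[EHSSTW] S. Evington, S. Hua, C. Schafhauser, A. Seth, A. Tikuisis, S. White, *Regular simple nuclear C\*-algebras*, arXiv:2610.09390.

[FH] E. Fadell, S. Husseini, *An ideal-valued cohomological index theory with applications to Borsuk–Ulam and Bourgin–Yang theorems*, Ergodic Theory Dynam. Systems 8\* (1988).

[H] U. Haagerup, *Quasitraces on exact C\*-algebras are traces*, C. R. Math. Acad. Sci. Soc. R. Can. 36 (2014).

[HV] R. H. Herman, L. N. Vaserstein, *The stable range of C\*-algebras*, Invent. Math. 77 (1984).

[MT] A. Megretski, S. Treil, *Power distribution inequalities in optimization and robustness of uncertain systems*, J. Math. Systems Estim. Control 3 (1993).

[O] OpenAI, *Cuntz comparison and Jiang–Su absorption* and *Nuclear dimension and Jiang–Su stability without elementary subquotients*, preprints, September 2026, github.com/openai/math.

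[OPR] E. Ortega, F. Perera, M. Rørdam, *The corona factorization property and refinement monoids*, Trans. Amer. Math. Soc. 363 (2011).

[PR] F. Perera, M. Rørdam, *AF-embeddings into C\*-algebras of real rank zero*, J. Funct. Anal. 217 (2004).

[R1] M. Rørdam, *A simple C\*-algebra with a finite and an infinite projection*, Acta Math. 191 (2003).

[R2] M. Rørdam, *The real rank of certain simple C\*-algebras*, in Advances in Operator Algebras and Mathematical Physics, Theta, 2005.

[RRT] A. G. Ravnanger, M. Rørdam, R. Toyota, *Proper infiniteness does not imply $K_1$-injectivity*, arXiv:2612.11305.

[RW] M. Rørdam, W. Winter, *The Jiang–Su algebra revisited*, J. Reine Angew. Math. 642 (2010).

[STW] C. Schafhauser, A. Tikuisis, S. White, *Nuclear C\*-algebras: 99 problems*, arXiv:2506.10902.

[Th] H. Thiel, *Ranks of operators and pureness of C\*-algebras*, arXiv:2610.06761.

[TV] H. Thiel, E. Vilalta, *The Global Glimm Property*, Trans. Amer. Math. Soc. 376 (2023).

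[V1] J. Villadsen, *Simple C\*-algebras with perforation*, J. Funct. Anal. 154 (1998).

[V2] J. Villadsen, *On the stable rank of simple C\*-algebras*, J. Amer. Math. Soc. 12 (1999).

[Vo] D. Voiculescu, *A non-commutative Weyl–von Neumann theorem*, Rev. Roumaine Math. Pures Appl. 21 (1976).

[W] F. Wehrung, *Embedding simple commutative monoids into simple refinement monoids*, Semigroup Forum 56 (1998).

[Z] S. Zhang, *A Riesz decomposition property and ideal structure of multiplier algebras*, J. Operator Theory 24 (1990).
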